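\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\mathbf{e}}

\title{LIFT-FACTORS OF $n$-VALUED MAPS AND A KODAIRA FIBRATION WITH HYPERBOLIC FUNDAMENTAL GROUP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a Kodaira fibration whose fundamental group is Gromov hyperbolic. In particular, there is a compact holomorphic family of smooth curves in which every essential loop of the base has pseudo-Anosov monodromy. An $n$-valued map is described by its set of lift-factors, as in the fixed point theory of Brown, Deconinck, Dekimpe and Staecker, and that set is then altered. Starting from a $3$-valued map of the Bolza surface, an exchange of lift-factors produces a holomorphic $n$-valued map of a finite cover that takes every geodesic to a filling family of geodesics. A tower of double covers of a product of two curves, branched along randomly chosen sheets over the graph of this map, is locally CAT(0) and has no flat plane in its universal cover.
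\end{abstract}

\noindent{\bf Keywords and Phrases:} $n$-valued map, lift-factor, orbit configuration space, Kodaira fibration, hyperbolic group, Bolza surface, branched covering

\medskip
\noindent{\bf Subject Classification:} 14J29, 20F67, 57K20, 57M12, 55R80

\section{Introduction}

A \emph{Kodaira fibration} is a holomorphic submersion of a compact complex surface $M$ onto a compact Riemann surface, with fibers that are connected and not all isomorphic. The base and the fiber then have genus at least two, so $M$ is aspherical and $\pi_1(M)$ is an extension of one surface group by another. We call a group \emph{hyperbolic} if it is so in the sense of Gromov \cite{gr}, and we call $M$ \emph{atoroidal} if $\pi_1(M)$ has no subgroup isomorphic to $\Z^2$.

Kapovich \cite{ka} proved that the total space of a Kodaira fibration is never a quotient of the complex ball. This leaves the question of whether it can be negatively curved in the coarse sense, that is, whether $\pi_1(M)$ can be hyperbolic. For smooth surface bundles over surfaces the corresponding question was raised in \cite{ka} and by Farb and Mosher \cite{fm}; see \cite{ddlrs} for a recent account. Kent and Leininger \cite{kl} constructed atoroidal smooth bundles. Their method provides no complex structure, and many of their bundles have signature zero \cite{lmr}, \cite{lrs}, whereas a Kodaira fibration has positive signature. To our knowledge, not even an atoroidal Kodaira fibration was known.

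Our aim is to prove that \emph{there is a Kodaira fibration with hyperbolic fundamental group} (Theorem \ref{main}). Like the examples of Kodaira \cite{ko} and Atiyah \cite{at}, it is a cover of a product of curves, branched over the graph of an \emph{$n$-valued map}, that is, a map $f$ from a surface $X$ to the space $D_n(X)$ of its $n$-point subsets. Brown, Deconinck, Dekimpe and Staecker \cite{bdds} study such a map by lifting it to the orbit configuration space
\[
F_n(\tilde X,\pi)=\{(x_1,\dots,x_n)\in\tilde X^n \mid \pi x_i\ne\pi x_j \text{ for } i\ne j\},\qquad \pi=\pi_1(X).
\]
The coordinates of the liftings are self-maps of $\tilde X$, the \emph{lift-factors} of $f$. They form a set that is invariant under composition with $\pi$ on both sides, and no two of them agree at any point. We use this description in the opposite direction. The set of lift-factors is the object that we construct, and $X$ and $n$ are determined only afterwards. Section \ref{liftsection} sets this up and defines a \emph{filling} $n$-valued map, one for which the image of any geodesic crosses every geodesic. It is reported in \cite{kl} that Thurston proposed looking for sufficiently complicated multisections of a product of surfaces, and that Wright pointed out the relevance of a filling condition.

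In Section \ref{bolzasection} we examine a $3$-valued map of the Bolza surface. Triples of automorphisms with disjoint graphs in genus two were used by Catanese and Rollenske \cite{cr} to obtain Kodaira fibrations of large slope. The map is not filling, but we prove that its failure is governed by six closed geodesics.

Additional lift-factors will collide with the given ones, and those must then be discarded. In Section \ref{exchangesection} we show how to add enough lift-factors to deal with prescribed closed geodesics while discarding very few. The idea is modeled on Falconer's sets with large projections in some directions and small projections in others \cite{fa}. Two such exchanges, carried out in Section \ref{fillingsection}, give a holomorphic filling $n$-valued map.

The last section passes to branched covers. The use of branching to destroy flat planes goes back to Gromov \cite{gr}; see also Brady \cite{br}. Covers of the kind we consider are known to be locally CAT(0), see \cite{lp}, but Stadler \cite{st} observed that branching can create new flat planes by folding. We prevent this by branching in stages, each time along just one sheet over each lift-factor. The genera that result are very large and we do not estimate them.

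\section{Lift-factors and flats}\label{liftsection}

Let $H$ be the hyperbolic plane and $G\subset PSL_2(\R)$ the $(2,3,8)$ triangle group. It is conjugate in $PSL_2(\mathbb C)$ to a subgroup of $PSL_2(\mathcal O)$, where $\mathcal O$ is the ring of integers of a number field, and congruences will refer to these matrices. We write $G(r)$ for the subgroup of elements congruent to $\pm1$ modulo $r$.

A set $A\subseteq G$ is \emph{periodic} if it is a union of cosets of a torsion-free normal subgroup $\pi$ of finite index, which we call a \emph{period}. Distinct elements $a,b\in G$ \emph{collide} if $ax=bx$ for some $x\in H$, that is, if $a^{-1}b$ is elliptic.

\begin{proposition}\label{dictionary}
Let $A$ be the union of $n$ distinct cosets $\pi g_1,\dots,\pi g_n$ of a period, and suppose that no two elements of $A$ collide. Then $A$ is the set of lift-factors of an $n$-valued map $f=\{f_1,\dots,f_n\}$ of $X=\pi\backslash H$, where the $f_i$ are holomorphic automorphisms.
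\end{proposition}

\begin{proof}
Since $\pi$ is normal, $g_i$ induces an automorphism $f_i$. The absence of collisions means that $(g_1,\dots,g_n)$ maps $H$ into $F_n(H,\pi)$. So $f$ is $n$-valued and this map is a lifting of it. By \cite[Section 2]{bdds}, the lift-factors are the $\gamma g_i$ with $\gamma\in\pi$.
\end{proof}

Geodesics will always be complete, and two geodesics \emph{cross} if they meet transversally. A \emph{flat} is a product $F=\ell\times m\subset H\times H$ of two geodesics. The graph $\gr(a)=\{(x,ax)\}$ of $a\in G$ meets $F$ in a line if $a\ell=m$, meets it transversally in one point if $a\ell$ crosses $m$, and misses it otherwise. In the second case we say that $a$ \emph{crosses} $F$. Let $Z(A)$ be the set of flats crossed by no element of $A$. It is closed, and it is invariant under $\pi\times\pi$ if $\pi$ is a period. We call $A$, or the corresponding map, \emph{filling} if $Z(A)=\emptyset$.

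A geodesic is \emph{minimal} if the closure of its orbit in the unit tangent bundle $T^1X$ is a minimal set of the geodesic flow. This does not depend on $\pi$, because in a finite regular cover the preimage of a minimal set is a union of minimal sets. If $\ell\subset H$ is minimal, then each neighborhood of $\ell$ in the space of geodesics contains $g\ell$ for infinitely many $g\in\pi$. If $Z(A)$ is not empty, then it contains a flat with two minimal factors.

Given geodesics $\ell_\nu$, we may pass to a subsequence for which their orbit closures in $T^1X$ converge in the Hausdorff metric. The geodesics of $H$ that lie over the limit form the \emph{limit set} $L$. Each of them is a limit of $\pi$-translates of the $\ell_\nu$, and $L$ contains a minimal geodesic.

\begin{lemma}\label{spiral}
If $L$ contains a lift of a closed geodesic $c$, and no $\ell_\nu$ projects to $c$, then $L$ contains a geodesic whose projection is not closed.
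\end{lemma}

\begin{proof}
Let $V$ be a small closed neighborhood of $c$ in $T^1X$. The orbits of the $\ell_\nu$ have arbitrarily long segments in $V$ but are not contained in $V$. A limit of endpoints of maximal such segments lies in $\partial V$. Its geodesic is asymptotic to $c$ and different from $c$.
\end{proof}

Fix a valuation $v$ on the algebraic numbers that extends the $2$-adic one, with $v(2)=1$. The \emph{depth} of $g\in G$ is $v(\tr^2g-4)$. It is invariant under conjugation and finite for $g\ne1$. If $\xi$ is an eigenvalue of $g$, then the depth is $2v(\xi^2-1)$. When $v(\xi^2-1)>1$ we have $v(\xi^{2j}-1)=v(\xi^2-1)+v(j)$, and so
\begin{equation}\label{powers}
\text{if $g$ has depth $3$, then $g^j$ has depth $3+2v(j)$.}
\end{equation}

\section{The Bolza Surface}\label{bolzasection}

The Bolza surface $\Sigma$ is the double cover of the sphere branched over the vertices $\pm\e_1,\pm\e_2,\pm\e_3$ of a regular octahedron. We denote its Weierstrass points by $\pm1,\pm2,\pm3$ and its hyperelliptic involution by $\iota$. We have $\Sigma=\Gamma\backslash H$ with $G/\Gamma=\Aut(\Sigma)$, and the faces of the octahedron lift to a tiling by equilateral triangles with angles $\pi/4$.

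The preimage $[j,k]$ of an edge of the octahedron is a simple closed geodesic of trace $\pm(2+2\sqrt2)$, which we also call an \emph{edge}. The three edges of a face lie in a one-holed torus $W(i,j,k)$ with geodesic boundary. Any two of them cross once and fill it, and opposite faces give complementary tori. By \cite{hs}, $\iota$ preserves every simple closed geodesic. A nonseparating one contains exactly two Weierstrass points, and a separating one contains none and has three on each side.

Regard the $\e_k$ as the imaginary units of the quaternions $\mathbb H$. The automorphisms that cover the tetrahedral rotation group form the binary tetrahedral group $T\subset\mathbb H$, with $\iota=-1$. The quaternions $q_k^\pm=(1\pm\e_k)/\sqrt2$ represent the six quarter-turns of the octahedron. Let $a_1\in\Aut(\Sigma)$ cover $q_1^+$ and put
\[
a_k=a_1\cdot\big(\overline{q_1^+}\,q_k^+\big),\qquad b_k=a_1\cdot\big(\overline{q_1^+}\,q_k^-\big),
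\]
where the factors in parentheses belong to $T$. On the Weierstrass points $a_k$ fixes $\pm k$, $b_k$ acts as $a_k^{-1}$, and
\[
a_1\colon 2\mapsto3\mapsto-2,\qquad a_2\colon3\mapsto1\mapsto-3,\qquad a_3\colon1\mapsto2\mapsto-1 .
\]

\begin{lemma}\label{six}
\begin{enumerate}[label=(\alph*)]
\item Among the six automorphisms $a_k,b_k$, only the pairs $\{a_k,b_k\}$ have coincidences. The automorphism $a_k^{-1}b_k$ has order four and its fixed points are $\pm k$.
\item For each $k$ and each nonzero $w\in H_1(\Sigma;\R)$, the classes $a_1w,a_2w,a_3w,b_kw$ form a basis. The same holds for the inverse automorphisms.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $a_k^{-1}b_k=-\e_k$, whose square is $\iota$. For any other pair the quotient has real part $1/2$, hence order six. It covers a rotation of order three about two face centers, and since its cube is $\iota$ it exchanges the two points over each center. This proves (a). The Lefschetz formula, and the fact that $\iota$ acts as $-1$, now show that the character of $T$ on $H_1(\Sigma;\R)$ is four times the real part. So $H_1(\Sigma;\R)\cong\mathbb H$, and (b) follows because $q_1^+,q_2^+,q_3^+,q_k^-$ is a basis of $\mathbb H$.
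\end{proof}

Let $A_0\subset G$ be the set of lift-factors of the $3$-valued map $\{a_1,a_2,a_3\}$, and $B_0$ that of $\{b_1,b_2,b_3\}$. A pair $(\ell,m)$ of geodesics of $\Sigma$ is \emph{uncrossed} if $m$ crosses none of the $a_k\ell$. Thus $Z(A_0)$ consists of the flats over uncrossed pairs. Such pairs exist, since
\begin{equation}\label{images}
\begin{array}{lll}
a_1[1,2]=[1,3], & a_2[1,2]=[2,-3], & a_3[1,2]=[-1,2],\\
a_1^{-1}[1,3]=[1,2], & a_2^{-1}[1,3]=[-1,3], & a_3^{-1}[1,3]=[-2,3].
\end{array}
\end{equation}
Indeed, $([1,2],m)$ is uncrossed exactly when $m$ lies in $W(1,-2,3)$ and does not cross $[1,3]$. Likewise $(\ell,[1,3])$ is uncrossed exactly when $\ell$ lies in $W(1,2,-3)$ and does not cross $[1,2]$. Each of these conditions confines the geodesic to a pair of pants.

The six edges $[j,k]$ with $j,k$ of the same sign will be called \emph{special}. The antipodal map and the cyclic permutation of the indices act transitively on them and permute the quarter-turns $q_k^+$. The reflection exchanging $\e_1$ and $\e_2$ preserves the set of special edges and takes these quarter-turns to their inverses. For this reason we write out arguments for one special edge and one order of the factors only.

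The elements
\begin{equation}\label{hh}
a_1^{-1}a_2=\tfrac12(1-\e_1+\e_2-\e_3),\qquad a_1^{-1}a_3=\tfrac12(1-\e_1+\e_2+\e_3)
\end{equation}
generate $T$. A geodesic of $H$ that does not cross its image under the rotation of order three about a point $c$ subtends an angle of at most $2\pi/3$ at $c$. Its distance $d$ from $c$ therefore satisfies
\begin{equation}\label{far}
\sinh d\ge s:=1/\sqrt3 .
\end{equation}
The inradius of our triangles has hyperbolic sine $0.371\ldots<s$. So a geodesic that satisfies \eqref{far} for the centers of two adjacent triangles does not separate them. Every geodesic meets the dual graph of the tiling, and it follows that \emph{no geodesic lamination of $\Sigma$ is invariant under $T$}.

\begin{lemma}\label{closedcase}
Let $(\ell,m)$ be uncrossed, with $\ell$ simple and closed. If $m$ is not a nonseparating simple closed geodesic, then $\ell$ is a special edge.
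\end{lemma}

\begin{proof}
Two of the curves $a_k\ell$ cross. If $\ell$ is nonseparating, this holds because three independent classes cannot span an isotropic subspace. If $\ell$ is separating, it holds because the three curves are not all equal and distinct separating geodesics cross in genus two.

Next we find a separating simple closed geodesic that crosses no $a_k\ell$. If $m$ is not one, then $m$ is not simple closed, so it lies in a component of $\Sigma\setminus\bigcup a_k\ell$ of negative Euler characteristic. A component of $\bigcup a_k\ell$ containing a crossing then fills a subsurface of Euler characteristic $-1$. This is a one-holed torus, and we take its boundary.

It follows that $\ell$ is nonseparating. By Lemma \ref{six}(b), two of the $a_k\ell$ lie in one of the two one-holed tori and the third lies in the other. Consider the two Weierstrass points of $\ell$. The images of $\{1,-1\}$ are three disjoint pairs, and the images of $\{1,-2\}$ are $\{1,-3\},\{-3,-2\},\{1,2\}$. Neither family can be distributed between two complementary triples. By symmetry we may therefore assume that $\ell$ passes through $1$ and $2$. Then $a_1\ell$ is disjoint from $a_2\ell$ and $a_3\ell$. Since $\iota\ell=\ell$, we see from \eqref{hh} that every lift of $\ell$ satisfies \eqref{far} for the centers of the triangles over the faces $(1,-2,\pm3)$ and $(-1,2,\pm3)$.

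Let $\tilde\ell$ and $\tilde\alpha$ be lifts of $\ell$ and $[1,2]$ through a common vertex $p$, and suppose that they are different. At each vertex of $\tilde\alpha$ there are four triangles on each side, and the middle two lie over the faces just listed. Joining their centers in order gives a path at bounded distance from $\tilde\alpha$, which $\tilde\ell$ must cross. It cannot do so between adjacent triangles. Hence it separates the centers $c_\pm$ of the two triangles that flank a triangle with a side on $\tilde\alpha$.

Use the hyperboloid $x^2+y^2-z^2=-1$, with $\tilde\alpha=\{y=0\}$ and $c_\pm=(\pm x_0,y_0,z_0)$. The circumradius $\rho$ of a triangle satisfies $\cosh\rho=(1+\sqrt2)/\sqrt3$, and
\[
x_0=\sinh\rho\,\sin\tfrac{\pi}4=0.686\ldots,\quad y_0=\sinh\rho\,\sin\tfrac{3\pi}8=0.897\ldots,\quad z_0=1.508\ldots
\]
We may assume $p=(\sinh t,0,\cosh t)$, where $t$ is a positive odd multiple of the half side length $t_0$, given by $\cosh 2t_0=1+\sqrt2$. A unit normal of $\tilde\ell$ is $(\sin\theta\cosh t,\cos\theta,\sin\theta\sinh t)$ with $\sin\theta>0$. Applying \eqref{far} to $c_\pm$ gives
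\[
x_0\cosh t\sin\theta\ \ge\ s+|y_0\cos\theta-z_0\sinh t\sin\theta| .
\]
Since $z_0\tanh t>x_0$, we deduce that
\[
\sin\theta\ge\frac{s}{x_0\cosh t},\qquad y_0\cos\theta\ge\frac{sz_0}{x_0}\tanh t>1.26\tanh t .
\]
For $t\ge3t_0$ we have $\tanh t>0.97$, which contradicts the second inequality. For $t=t_0$ the first gives $\sin\theta>0.64$, so $y_0\cos\theta<0.7$, while the second gives $y_0\cos\theta>0.8$. Therefore $\ell=[1,2]$.
\end{proof}

To treat other geodesics we use standard facts about laminations \cite{cb} and the following construction. Let $m$ be a geodesic of $\Sigma$ that crosses itself. Divide its lifts into classes by the equivalence relation generated by crossing, and call the closed convex hull of a class a \emph{hull} of $m$. The union of a class is connected, so a geodesic that crosses none of its members misses the interior of its hull. In particular distinct hulls have disjoint interiors. Hence the boundary geodesics of the hulls project to simple geodesics, and these are crossed neither by $m$ nor by any geodesic that does not cross $m$.

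\begin{proposition}\label{classification}
Let $(\ell,m)$ be uncrossed, with $\ell$ minimal. If $m$ is not a nonseparating simple closed geodesic, then $\ell$ is a special edge. The same holds with the roles of $\ell$ and $m$ exchanged.
\end{proposition}

\begin{proof}
The closure of $m$, or of a boundary geodesic of a hull of $m$, contains a minimal lamination $\mu$ that crosses no $a_k\ell$.

We first show, without using the hypothesis on $m$, that if $\ell$ is simple then it is closed. Otherwise its closure $\lambda$ is a minimal lamination that does not lie in a pair of pants. By Lemma \ref{closedcase} for the inverse automorphisms and \eqref{images}, $\mu$ is not a closed geodesic either. Each $a_k\lambda$ equals $\mu$ or is disjoint from it. If all are equal to $\mu$, then $\lambda$ is $T$-invariant. If one is disjoint from $\mu$, then it and $\mu$ fill complementary one-holed tori. In that case every $a_k$ takes the boundary of the torus filled by $\lambda$ to that of the torus filled by $\mu$, so the first of these curves is $T$-invariant. Both cases are impossible.

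For simple $\ell$ the proposition now follows from Lemma \ref{closedcase}. Suppose that $\ell$ crosses itself. By what we have proved, with the roles exchanged, $\mu$ is a special edge. So $\ell$ lies in a pair of pants $P$, one of whose boundary curves $c$ separates $\Sigma$. Being minimal, $\ell$ stays at positive distance from $\partial P$. A simple geodesic in the interior of $P$ spirals to $\partial P$ at both ends. If it did not cross $\ell$, we could shorten it to an essential arc disjoint from $\ell$, and $\ell$ would lie in an annulus. Thus all boundary geodesics of a hull of $\ell$ lie over $\partial P$, and the hull is a universal cover of $P$. It follows that $(c,m)$ is uncrossed, contrary to Lemma \ref{closedcase}.
\end{proof}

\section{Exchange of lift-factors}\label{exchangesection}

For a periodic set $B\subseteq B_0$, let $\Delta(B)$ be the set of elements of $A_0$ that collide with an element of $B$, and put
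\[
A(B)=B\cup\big(A_0\setminus\Delta(B)\big).
\]
This set is periodic and has no collisions. We want $B$ to meet certain cosets of cyclic groups while $\Delta(B)$ remains small. The tool is that a homomorphism to $\Z$ vanishes on elliptic elements, and the next lemma will supply enough homomorphisms.

\begin{lemma}\label{homology}
Let $\mathcal C$ be a finite set of closed geodesics of $\Sigma$. Every finite index subgroup of $\Gamma$ contains a finite index normal subgroup $N$ of $G$ with the following property: the closed geodesics of $N\backslash H$ over $\mathcal C$ are simple, and any at most four of them are linearly independent in rational homology.
\end{lemma}

\begin{proof}
Add the edges to $\mathcal C$, so that each member crosses another. Let $\ell,\ell'\subset H$ be lifts of members that cross or are equal; there are finitely many such pairs modulo $\Gamma$. The elements $g\in\Gamma$ for which $g\ell'$ crosses $\ell$ form finitely many double cosets of the stabilizers of $\ell$ and $\ell'$. Double cosets of finitely generated subgroups of a surface group are closed in the profinite topology \cite{ni}. So we can choose a finite index normal subgroup $N_1$ of $G$, inside the given subgroup, that misses all those double cosets that do not contain $1$. In $S_1=N_1\backslash H$ the curves over $\mathcal C$ are then simple, and all crossings of any two of them have the same sign. Hence they are nonseparating, and two of them with proportional classes are disjoint.

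Let $S\to S_1$ be the cover with group $V=H_1(S_1;\Z/p)$, where $p$ is a large prime, and let $N=\pi_1(S)$. Suppose that $z=\sum c_j\delta_j$ is null-homologous, where the $\delta_j$ are at most four distinct curves of $S$ over $\mathcal C$ and $c_1\ne0$. Let $\delta$ be the image of $\delta_1$ in $S_1$, and $\mu$ the union of the curves of $S_1$ over $\mathcal C$ homologous to $\pm\delta$. Each component of $S_1\setminus\mu$ has two boundary circles, and hence positive genus. Call a complex character of $V/\langle\delta\rangle$ \emph{generic} if it is nontrivial on the homology of each of these components and on each curve over $\mathcal C$ that is not in $\mu$. The proportion of characters that are not generic is $O(1/p)$.

Let $\omega$ be generic, and apply the projection $P_\omega$ onto the $\omega$-eigenspace to chains. It annihilates the $\delta_j$ that are not over $\mu$, because $\omega$ is nontrivial on their stabilizers. So $P_\omega z$ is the boundary of a linear combination of the components over $S_1\setminus\mu$. These components are also annihilated by $P_\omega$, so $P_\omega z=0$ as a chain. Writing the $\delta_j$ over $\delta$ as $t_j\delta_1$, with distinct $t_j\in V/\langle\delta\rangle$, we find $\sum c_j\omega(t_j)=0$. But as $\omega$ ranges over all characters, $|\sum c_j\omega(t_j)|^2$ has mean $\sum|c_j|^2$ and is at most $4\sum|c_j|^2$. It is therefore nonzero for at least a quarter of them, a contradiction for large $p$.
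\end{proof}

Given $g_1,\dots,g_K\in G$ and $I\subseteq\{1,\dots,K\}$, let $g_I$ be the product of the $g_i$, $i\in I$, in increasing order. A \emph{$K$-cube} is a family $\{xg_I\}$ with $x\in G$, where $I$ runs over all subsets. Its \emph{depth} is the largest depth of a $g_I$ with $I\neq\emptyset$. Left and right translates of a cube are cubes of the same depth.

\begin{theorem}\label{exchange}
Let $\mathcal C$ be a finite $\Aut(\Sigma)$-invariant set of simple closed geodesics. There are an integer $K$ and periodic sets $B_\nu\subseteq B_0$, for $\nu\ge1$, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item Let $b$ be a lift of $b_k$, and let $\gamma\in\Gamma$ represent a member of $\mathcal C$ that contains neither $k$ nor $-k$. Then $b\gamma^{2j}\in B_\nu$ for some $j$.
\item For every $d$, if $\nu$ is sufficiently large, then $\Delta(B_\nu)$ contains no $K$-cube of depth at most $d$.
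\end{enumerate}
\end{theorem}

\begin{proof}
Let $\Gamma^\iota\subset G$ be the preimage of $\{1,\iota\}$. Its abelianization is $(\Z/2)^6$ modulo $(1,\dots,1)$, and half-turns about points over different Weierstrass points have different images in it. Choose $N$ as in Lemma \ref{homology}, inside the commutator subgroup of $\Gamma^\iota$.

Call a pair $\epsilon=(aN,bN)$ a \emph{conflict} if it has colliding representatives $a\in A_0$ and $b\in B_0$. There are finitely many conflicts, and we fix such representatives for each. By Lemma \ref{six}, they lift $a_k$ and $b_k$ for some $k$, and $e=a^{-1}b$ is a rotation of order four about a point over $\pm k$. Let $\Lambda_\epsilon=\langle N,e\rangle$.

Let $\gamma$ be as in (a) for this $k$, and let $\delta$ be the image of its axis in $N\backslash H$. No power of $e$ reverses $\delta$. Indeed, such a power would be congruent modulo $N$ to a half-turn about a point of the axis. It would then be $e^2$, and this is excluded by the choice of $N$ because $\gamma$ avoids $\pm k$. So Lemma \ref{homology} gives $\sum_{i=0}^3e^i[\delta]\ne0$, which means that $[\delta]\ne0$ in $H_1(\Lambda_\epsilon;\Q)$. There are finitely many such $\delta$, so some homomorphism $\chi_\epsilon\colon\Lambda_\epsilon\to\Z$ is nonzero on all of them. For $g\in aN\cup bN$ put $\phi_\epsilon(g)=\chi_\epsilon(a^{-1}g)$. Then $\phi_\epsilon(gh)=\phi_\epsilon(g)+\chi_\epsilon(h)$ for $h\in N$, and \emph{$\phi_\epsilon$ takes equal values on colliding elements}.

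Now let $Q=G/(N\cap G(2^\nu))$, and let $c\colon Q\to\Z$ be an injection whose values are powers of $2$. We view $c$ as a function on $G$. Choose distinct primes $p_\epsilon>2\max c$ that divide none of the finitely many nonzero integers $\chi_\epsilon(\gamma^{2|Q|})$. Define
\[
B_\nu=\{b\in B_0\mid \phi_\epsilon(b)\equiv c(b)\bmod p_\epsilon \text{ for every conflict $\epsilon$ involving } bN\}.
\]
This is a periodic set. On the elements $b\gamma^{2|Q|j}$ the function $c$ is constant, while each relevant $\phi_\epsilon$ is an affine function of $j$ with slope prime to $p_\epsilon$. So (a) follows from the Chinese remainder theorem.

For (b) we use the following consequence of Hindman's theorem \cite{hi} and compactness. Given the number of colors, there is a $K$ such that every coloring of the subsets of $\{1,\dots,K\}$ admits nonempty sets $I_1,\dots,I_6$, with $\max I_j<\min I_{j+1}$, all of whose nonempty unions have the same color. We take twice as many colors as there are conflicts, so that $K$ does not depend on $\nu$.

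Let $\{xg_I\}\subseteq\Delta(B_\nu)$ be a $K$-cube, and choose $b_I\in B_\nu$ colliding with $xg_I$. Fix matrices for $x$ and the $g_i$, and a matrix for one element in each class of $Q$. If $\hat b_I$ is the matrix chosen for the class of $b_I$, then
\[
\tr(\hat b_I^{-1}xg_I)\equiv\pm\sqrt2 \pmod{2^\nu}.
\]
Color $I$ by this sign and by the conflict $(xg_IN,b_IN)$. Take $I_1,\dots,I_6$ as above, with common conflict $\epsilon$, and put $x'=xg_{I_1}$ and $h_j=g_{I_j}$. The elements $x'h_J$, for $J\subseteq\{2,\dots,6\}$, lie in one coset of $N$, so $h_2,\dots,h_6\in N$. Each number
\[
\phi_\epsilon(x'h_J)=\phi_\epsilon(x')+\sum_{j\in J}\chi_\epsilon(h_j)
\]
is congruent modulo $p_\epsilon$ to the value of $c$ on the element chosen to collide with $x'h_J$. A congruence $c_1+c_2\equiv c_3+c_4$ among values of $c$ forces $\{c_1,c_2\}=\{c_3,c_4\}$. Applied to $J=\emptyset,\{j,j'\},\{j\},\{j'\}$, this shows that at most one $\chi_\epsilon(h_j)$ is nonzero modulo $p_\epsilon$. Keep four of the $h_j$ for which it vanishes and rename them $h_1,\dots,h_4$, in order. The corresponding colliding elements have the same value of $c$, and so the same class in $Q$. Thus there is $y\in SL_2(\mathcal O)$ with
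\begin{equation}\label{hyperplane}
\tr(yh_J)\equiv\sqrt2\pmod{2^\nu}\qquad\text{for all } J\subseteq\{1,2,3,4\}.
\end{equation}

If (b) fails, this occurs for arbitrarily large $\nu$ with all $h_j$ of depth at most $d$. By compactness of the $v$-adic completion of $\mathcal O$, we obtain matrices over a $2$-adic field for which \eqref{hyperplane} is an equality and $\tr h_j\ne\pm2$. Let $V_j$ be the span of the $h_J$ with $J\subseteq\{1,\dots,j\}$. Since $\dim V_0=1$ and $\dim V_4\le4$, we have $V_{j-1}h_j\subseteq V_{j-1}$ for some $j$. The matrix $h_j-1$ is invertible, so $V_{j-1}(h_j-1)=V_{j-1}$. But the functional $u\mapsto\tr(yu)$ vanishes on $V_{j-1}(h_j-1)$ and takes the value $\sqrt2$ at $1\in V_{j-1}$. This contradiction proves (b).
\end{proof}

We will apply (a) as follows. If a lift $b$ of $b_k$ crosses $\ell\times m$ and $\gamma$ translates $\ell$, then all $b\gamma^{2j}$ cross it. If $\gamma$ translates $m$, the same is true of $\gamma^{2j}b=b(b^{-1}\gamma b)^{2j}$. Since $b_k$ fixes $\pm k$, we obtain:

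\begin{corollary}\label{catch}
Suppose that a flat is crossed by a lift of $b_k$, and that one of its factors lies over a member of $\mathcal C$ that avoids $\pm k$. Then it is crossed by an element of each $B_\nu$.
\end{corollary}

\section{A filling $n$-valued map}\label{fillingsection}

We must make sure that discarding $\Delta(B_\nu)$ leaves no new flat uncrossed. A flat in $Z(A_0)$ will be called \emph{special} if both factors lie over special edges. By \eqref{images}, if the first edge is $[1,2]$ then the second is $[1,3]$. We consider periodic sets $A$ with the property
\begin{itemize}
\item[$(*)$] every flat in $Z(A)$ that has a minimal factor belongs to $Z(A_0)$.
\end{itemize}
The depth of a closed geodesic of $\Sigma$ means the depth of a primitive element of $\Gamma$ that represents it.

\begin{lemma}\label{limit}
Let $A$ satisfy $(*)$, and let $\Delta_\nu\subseteq\Delta(B_\nu)$ for sets $B_\nu$ as in Theorem \ref{exchange}. Suppose that for infinitely many $\nu$ there is a flat $\ell_\nu\times m_\nu$ in $Z(A\setminus\Delta_\nu)$ but not in $Z(A)$. Then, for a subsequence:
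\begin{enumerate}[label=(\alph*)]
\item no $\ell_\nu$ or $m_\nu$ lies over a closed geodesic of depth $3$;
\item the limit sets of $(\ell_\nu)$ and $(m_\nu)$ contain the factors of a special flat in $Z(A)$;
\item if that flat lies over $([1,2],[1,3])$, then $\ell_\nu$ projects into $W(1,2,-3)$ and $m_\nu$ into $W(1,-2,3)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\pi\subseteq\Gamma$ be a period of $A$. All elements of $A$ that cross $\ell_\nu\times m_\nu$ lie in $\Delta_\nu$. If a factor is the axis of $\gamma\in\pi$, then these elements contain a $K$-cube whose generators are all equal to one conjugate of $\gamma$. So (a) follows from \eqref{powers} and Theorem \ref{exchange}(b). For the same reason no closed geodesic occurs as a factor infinitely often. By Lemma \ref{spiral}, the limit sets $L$ of $(\ell_\nu)$ and $L'$ of $(m_\nu)$ both contain geodesics whose projections are not closed.

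We claim that $\ell\times m\in Z(A)$ whenever $\ell\in L$, $m\in L'$ and one of them is minimal. Suppose that $a\in A$ crosses this flat and that $\ell$ is minimal; the other case is the same. Choose $g_1,\dots,g_K\in\pi$ successively, with $g_i\ell$ so close to $\ell$ that all $ag_I$ cross $\ell\times m$. There are infinitely many choices at each step, so we may arrange that $g_I\ne1$ for $I\ne\emptyset$. For large $\nu$, the $ag_I$ also cross a $(\pi\times\pi)$-translate of $\ell_\nu\times m_\nu$. Then $\Delta_\nu$ contains a translate of this fixed cube, which is impossible.

By $(*)$ these flats lie in $Z(A_0)$. Proposition \ref{classification} now shows that all minimal geodesics of $L$ and $L'$ lie over special edges, and (b) follows. In the situation of (c), $L$ projects into $W(1,2,-3)$. It misses the boundary, which is minimal and is not an edge. Hausdorff convergence then places $\ell_\nu$ over this torus for large $\nu$, and the argument for $m_\nu$ is the same.
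\end{proof}

Near the special flats we will protect half of the lift-factors from being discarded. The orbifold $\Sigma/\langle\e_k\rangle$ is a sphere with two cone points of order four, the images of $\pm k$, and two of order two. Let $\lambda_k$ be the homomorphism from its group to $\Z/2$ that takes the generators of order four to $0$ and those of order two to $1$, and let $\Gamma_k=\Gamma\cap\ker\lambda_k$. An edge is represented by the product of the half-turns about its endpoints. So \emph{$\lambda_k$ is nonzero on an edge exactly when it has an endpoint $\pm k$}.

\begin{lemma}\label{annulus}
Let $\ell,m\subset H$ project into $W(1,2,-3)$ and $W(1,2,3)$ respectively. Suppose that both projections come sufficiently close to $\alpha=[1,2]$ in $T^1\Sigma$, that neither equals $\alpha$, and that at most one has an end asymptotic to $\alpha$. If no $\Gamma_1$-translate of $\ell$ crosses $m$, then one of the projections is a closed geodesic of depth $3$.
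\end{lemma}

\begin{proof}
Up to isotopy, each of the two tori consists of an annulus $U$ about $\alpha$ and a band joining its two sides. The bands follow the medians of the two faces through $-3$ and $3$, so they are disjoint. The union of $U$ and the bands has an annulus as its complement, and so is $\pi_1$-injective. Color $\ell$ and its band red, and $m$ and its band blue.

Pass to the double cover $\Gamma_1\backslash H$. Since $\lambda_1(\alpha)=1$, we obtain one annulus with two red and two blue bands, each attached once to each side. The universal cover of this annulus is a strip, with red attaching places, or \emph{slots}, at the integers on each side and blue slots at the half-integers. Represent the two geodesics by reduced paths. Their passages through the annulus lift to chords of the strip, and this family of chords is invariant under translation by $2$. A \emph{bridge} joins slots on opposite sides. A \emph{turn} joins two different slots on one side, or joins a slot to an end of the strip, in which case its length is infinite. A turn is \emph{long} if its length is at least $2$.

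No red chord is linked with a blue one, for then the geodesics would cross. By the closeness hypothesis, each color has a bridge or a long turn. A long turn encloses a translate of each slot of the other color on its side. It therefore excludes bridges of the other color. It also excludes long turns of the other color on the same side: one of the two turns is finite, and we can move an endpoint of the longer one under the shorter one.

Suppose that one color, say red, has no bridge. Then it has a long turn, say on the upper side. So blue has no bridge and has a long turn on the lower side. The upper blue turns have length $1$, so the blue path uses both bands and every blue slot is an endpoint of a chord. But the lower red turns have length $1$, so each encloses just one blue slot, and it is linked with a chord from that slot. Hence both colors have bridges, and there are no long turns.

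If some color uses only one band, then it has no turns. The translates of a bridge of the other color cut the strip into quadrilaterals, each with one slot of that band on each side. So all chords of the first color are translates of one bridge.

If each color uses both bands, then every slot is used, and again there are no turns. Choose one bridge at each upper slot, periodically. Consecutive slots have different colors, so we get a strictly increasing periodic map from upper slots to lower slots, which must be a translation. As the choice was arbitrary, all red chords are integer translates of one bridge.

In either case one of the geodesics projects to a simple closed geodesic in its torus that crosses $\alpha$ once. It is represented by some $\gamma^j\delta$, where $\gamma,\delta,\gamma\delta$ represent the three edges of the face. Put $x=2+2\sqrt2$. The traces $t_j$ of $\gamma^j\delta$ satisfy $t_0,t_1\in\{\pm x\}$ and $t_{j+1}=\pm xt_j-t_{j-1}$. Since $2x\equiv x^2\equiv0\pmod4$, we get $t_j\equiv x\pmod4$. Therefore $v(t_j\pm2)=3/2$, and the depth is $3$.
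\end{proof}

\begin{proposition}\label{first}
There is a periodic set $B'\subseteq B_0$ such that $A(B')$ satisfies $(*)$ and $Z(A(B'))$ contains no special flat.
\end{proposition}

\begin{proof}
Apply Theorem \ref{exchange} to the set of edges. Fix lifts $\tilde a_k$ of the $a_k$, and give a lift $g$ of $a_k$ or $b_k$ the \emph{label} $\lambda_k(\tilde a_k^{-1}g)$. Colliding elements have the same label. Let $B'_\nu$ consist of the elements of $B_\nu$ with label $1$. Then $\Delta(B_\nu')$ is disjoint from the cosets $\tilde a_k\Gamma_k$.

Consider a flat over $([1,2],[1,3])$. It is crossed by a lift $b$ of $b_3$, because $b_3[1,2]=[1,-2]$ crosses $[1,3]$. Multiplying $b$ on the left by the primitive translation in $\Gamma$ along the second factor changes its label, since $b_3^{-1}[1,3]=[2,3]$. So we may take the label to be $1$. The edge $[1,2]$ avoids $\pm3$, and hence Theorem \ref{exchange}(a) gives an element of $B'_\nu$ that crosses the flat. By symmetry this applies to every special flat.

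Suppose that $(*)$ fails for $A(B'_\nu)$ for all $\nu$. Apply Lemma \ref{limit} to $A_0$, the sets $\Delta(B'_\nu)$ and flats $\ell_\nu\times m_\nu$ that witness the failure. We may assume that we are in the situation of part (c). Now $a_1^{-1}W(1,-2,3)=W(1,2,3)$, and no $\Gamma_1$-translate of $\ell_\nu$ crosses $\tilde a_1^{-1}m_\nu$. By part (a), neither of these two geodesics lies over $[1,2]$, which has depth $3$. One of them is minimal, and so has no end asymptotic to $[1,2]$. Thus Lemma \ref{annulus} applies for large $\nu$, and it contradicts part (a).
\end{proof}

A second exchange removes the remaining flats.

\begin{theorem}\label{filling}
There is a periodic filling set $A\subset G$ without collisions. That is, some finite cover $X$ of the Bolza surface has a holomorphic $n$-valued map $f=\{f_1,\dots,f_n\}$ such that, for any geodesics $\ell,m$ of $X$, some $f_i(\ell)$ crosses $m$.
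\end{theorem}

\begin{proof}
Let $A'=A(B')$, and consider a flat in $Z(A')$ with minimal factors, lying over a pair $(\ell,m)$ in $\Sigma$. By $(*)$ and Proposition \ref{classification}, either one of $\ell,m$ is a special edge, or both are nonseparating simple closed geodesics that are not special.

There are only finitely many pairs of the second kind. Otherwise take a sequence of distinct ones and form the limit sets $L,L'$ of the corresponding flats. Every product of a member of $L$ and a member of $L'$ lies in $Z(A')\cap Z(A_0)$. By Lemma \ref{spiral}, one of the two sets, say $L'$, contains a geodesic whose projection is not closed. So $L$ contains a lift of a special edge. By Lemma \ref{spiral} again, $L$ also contains a geodesic whose projection is not closed, and then $L'$ contains a lift of a special edge. This contradicts Proposition \ref{first}.

Let $\mathcal C$ consist of the curves in these finitely many pairs, the edges, the curves $\partial W(i,j,k)$, and all their images under $\Aut(\Sigma)$. Take the sets $B_\nu$ of Theorem \ref{exchange} for this $\mathcal C$. Corollary \ref{catch} applies to our flat in each case:
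\begin{itemize}
\item Let the pair be of the second kind. Since $\ell$ has only two Weierstrass points, it avoids $\pm k$ for some $k$. The nonzero class of $m$ has intersection number zero with the three $a_j\ell$. By Lemma \ref{six}(b), $m$ crosses $b_k\ell$.
\item Let $\ell=[1,2]$. If $m\ne\partial W(1,-2,3)$, then $m$ crosses $b_3\ell=[1,-2]$, because this edge and $[1,3]$ fill the torus; and $\ell$ avoids $\pm3$. If $m$ is the boundary, then it crosses $b_1\ell=[1,-3]$ and contains no Weierstrass point.
\item Let $m=[1,3]$. If $\ell\ne\partial W(1,2,-3)$, then $\ell$ crosses $b_2^{-1}m=[1,-3]$, and $m$ avoids $\pm2$. If $\ell$ is the boundary, then it crosses $b_1^{-1}m=[1,-2]$ and contains no Weierstrass point.
\end{itemize}
On the other hand, $Z(A')$ has no special flat, so Lemma \ref{limit}(b) gives $Z(A'\setminus\Delta(B_\nu))=Z(A')$ for large $\nu$. Therefore the set
\[
A=A(B'\cup B_\nu)=\big(A'\setminus\Delta(B_\nu)\big)\cup B_\nu
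\]
crosses every flat with minimal factors, and hence every flat.
\end{proof}

\section{Branched coverings}\label{branchsection}

Fix $A$ as in Theorem \ref{filling}. The graphs $\gr(a)$, $a\in A$, are totally geodesic complex curves in $H\times H$. By periodicity there is $\eta>0$ such that any two are at distance at least $\eta$. The lines in which they meet a flat are disjoint, hence parallel. We call the components of the complement of these lines in the flat \emph{panels}. A panel is an open strip, half-plane or plane, and it is \emph{crossed} if it meets one of the graphs.

The space of flats with a marked point is compact modulo a period. So there are $R,\theta>0$ such that every point of a flat $\ell\times m$ is within $R/4$ of a point of $\gr(a)\cap(\ell\times m)$, for some $a\in A$ such that $a\ell$ crosses $m$ at an angle of at least $\theta$. A \emph{cell} is a square of side $R$ in a flat, and it is \emph{marked} by those $a$ that have this property for its center. A \emph{$u\times k$ block} is a rectangle divided into $u$ rows of $k$ cells.

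Choose a period $\pi$ whose nontrivial elements have translation length greater than $2R$, and let $C_1,\dots,C_n$ be its cosets in $A$. If $\gr(a)$ and $\gr(b)$ meet a flat in lines, then the distance between these lines is the translation length of $a^{-1}b$ divided by $\sqrt2$. Thus
\begin{equation}\label{apart}
\text{distinct lines in a flat that come from the same $C_i$ are more than $R$ apart.}
\end{equation}

We will construct complex surfaces $Y_n\to\dots\to Y_1\to Y_0=H\times H$. The composition $Y_i\to Y_0$ will have degree $2^i$, be branched only over the graphs from $C_1,\dots,C_i$, and be equivariant for $\pi_i\times\pi_i$, for some period $\pi_i\subseteq\pi$. Given $Y_{i-1}$, the preimage of $\gr(a)$ for $a\in C_i$ has $2^{i-1}$ components, or \emph{sheets}. A \emph{selection} $E_i\subset Y_{i-1}$ is a union of exactly one sheet over each of these graphs that is invariant under $\pi'\times\pi'$ for some period $\pi'\subseteq\pi_{i-1}$. The next lemma is the base change step of \cite{ko}, \cite{at}; compare \cite{cr}.

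\begin{lemma}\label{double}
For every selection there is a double cover $Y_i\to Y_{i-1}$, branched exactly along $E_i$ and equivariant for some $\pi_i\times\pi_i$.
\end{lemma}

\begin{proof}
The quotient $M'$ of $Y_{i-1}$ by $\pi'\times\pi'$ is a surface bundle over $\pi'\backslash H$. Its fiber is connected, because each earlier double cover is branched on it. Let $E'\subset M'$ be the image of $E_i$, and consider its dual class in $H^2(M';\Z/2)$. After a double cover in the second factor, this class vanishes on the fiber. Its component in the term $E^{1,1}$ of the Serre spectral sequence then vanishes on a finite cover of the base, and the remaining component in $E^{2,0}$ vanishes on a further double cover of the base. The Gysin sequence now gives a class in $H^1(M'\setminus E';\Z/2)$ that is nonzero on every meridian. Pull the resulting branched cover back to $Y_{i-1}$.
\end{proof}

We give $Y_i$ the lifted length metric. A finite cover of a closed nonpositively curved manifold, branched along a totally geodesic submanifold of codimension two, is locally CAT(0) (\cite[4.4]{gr}; see \cite[Section 3]{lp}). So the universal cover $\tilde Y_i$ is a proper cocompact CAT(0) space. A small circle in a panel about a crossing point is a meridian of the graph. Hence a continuous lift of a panel to $Y_i$ avoids the ramification locus, and it projects to a lift in $Y_{i-1}\setminus E_i$.

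\begin{proposition}\label{selection}
Given $Y_{i-1}$, there are a selection $E_i$ and integers $u_i,k_i\ge1$ such that a panel has no continuous lift to $Y_{i-1}\setminus E_i$ in either of the following cases.
\begin{enumerate}[label=(\alph*)]
\item It contains a $u_i\times k_i$ block in which at least $u_ik_i/2n$ cells are marked by elements of $C_i$.
\item It is a strip of width at most $u_iR$ that meets $\gr(c)$ for some $c\in C_i$.
\end{enumerate}
\end{proposition}

\begin{proof}
The stabilizer of $\gr(a)$ in $\pi_{i-1}\times\pi_{i-1}$ consists of the pairs $(g,aga^{-1})$. After replacing $\pi_{i-1}$ by a smaller period, we may assume that for all $a\in C_i$ it preserves each sheet over $\gr(a)$.

Let $r$ be an odd prime and $\pi(k)=\pi_{i-1}\cap G(r^k)$. The index of $\pi(k)$ is at most exponential in $k$. If $1\ne g\in\pi(k)$, then some Galois conjugate of an entry of $g\mp1$ has absolute value at least $r^k$. So the word length of every conjugate of $g$ is at least a fixed multiple of $k\log r$. We fix $r$ so large that, for all $k\ge1$, such a $g$ moves every point of $H$ by more than $2Rk$.

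For each coset of $\pi(k)$ in $C_i$, choose a sheet over the graph of a representative, uniformly and independently. The $(\pi(k)\times\pi(k))$-translates of these sheets form a random selection $E$. A set that meets sheets belonging to $j$ different cosets misses $E$ with probability at most $\exp(-2^{-n}j)$.

Let $u\le k$. Consider the maps of a $u\times k$ rectangle into $\tilde Y_{i-1}$ obtained by restricting a lift of a panel to a block in which at least $uk/2n$ cells are marked by elements of $C_i$. We call them \emph{tests}. The marks of different cells are different elements $a,b$, and $a^{-1}b$ moves some point by at most $2Rk$. They therefore lie in different cosets of $\pi(k)$. So the probability that none of these marked points of a given test lies over $E$ is at most $\exp(-2^{-n}uk/2n)$.

There is $\varepsilon>0$, depending only on $R,\theta,\eta$, such that if a marked point of a test lies over $E$, then every test uniformly $\varepsilon$-close to it also has a point over $E$. Indeed, for small $\varepsilon<\eta/2$ the transverse crossing persists and moves by less than $\eta/2$ in the rectangle, whereas distinct sheets over the same graph are at distance at least $2\eta$.

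A test is locally isometric, so it is an isometric embedding in the CAT(0) space $\tilde Y_{i-1}$. By convexity of the metric, two tests are uniformly $\varepsilon$-close if their corners are. Balls in $\tilde Y_{i-1}$ grow at most exponentially. Hence there is a family of at most $e^{Ck}$ tests whose translates, under the lifts of $\pi(k)\times\pi(k)$, come $\varepsilon$-close to every test, where $C$ does not depend on $u$ or $k$. Fix $u=u_i$ with $2^{-n}u/2n>C$. Then $E$ has the property required in case (a) with probability tending to $1$ as $k\to\infty$.

A strip as in (b) is determined by the two elements $a,b$ that give its boundary lines, and $a^{-1}b$ has bounded translation length. So there are finitely many such strips modulo $\pi_{i-1}\times\pi_{i-1}$, and the number of their lifts to $Y_{i-1}$ modulo $\pi(k)\times\pi(k)$ is at most exponential in $k$. Take one strip, met by $\gr(c)$. Let $\gamma\in\pi(1)$ be a nontrivial power of $a^{-1}b$. The pair $(\gamma,a\gamma a^{-1})$ translates the strip along itself, so the strip is crossed by all the elements
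\[
a\gamma^ja^{-1}c\gamma^{-j}=c\,\zeta^j\gamma^{-j}\in C_i,\qquad\text{where }\zeta=c^{-1}a\gamma a^{-1}c .
\]
The axes of $\zeta$ and $\gamma$ cross, so $\zeta\ne\gamma$. If the elements for $j$ and $j'$ are congruent modulo $\pi(k)$, then taking $r$-adic logarithms gives
\[
(j-j')(\log\zeta-\log\gamma)\equiv0\pmod{r^k}.
\]
So these elements represent at least $r^{k-k_0}$ cosets, with $k_0$ independent of $k$. A given lift of the strip thus misses $E$ with probability at most $\exp(-2^{-n}r^{k-k_0})$. Hence the property required in case (b) also holds with probability tending to $1$, and any large $k$ will serve as $k_i$.
\end{proof}

Construct the tower by alternating Proposition \ref{selection} and Lemma \ref{double}.

\begin{corollary}\label{nolift}
No crossed panel has a continuous lift to $Y_n$.
\end{corollary}

\begin{proof}
Let $w\le\infty$ be the width of the panel. If $w\le R$, then case (b) applies for some $i$. Otherwise let $u$ be the largest of the numbers $1,u_1,\dots,u_n$ for which $uR<w$, and let $k=k_1\cdots k_n$. The panel contains a $u\times k$ block, and for some $i$ at least $uk/n$ of its cells are marked by elements of $C_i$. If $u_iR\ge w$, then case (b) applies. If not, then $u_i\le u$, and the block is covered by at most $2uk/u_ik_i$ of its $u_i\times k_i$ subblocks. One of these is as in case (a).
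\end{proof}

\begin{proposition}\label{noflat}
The space $\tilde Y_n$ contains no isometrically embedded Euclidean plane.
\end{proposition}

\begin{proof}
Suppose that $P$ is such a plane, and let $q\colon\tilde Y_n\to H\times H$ be the projection. A component of the preimage of a graph is mapped homeomorphically onto that graph, preserving the lengths of paths. Since $q$ does not increase distances, the component is convex. It is negatively curved, so its intersection with $P$ is empty, a point, a segment, a ray or a line. These intersections are disjoint and locally finite.

Remove from $P$ those intersections that are lines, and let $U$ be a component of what remains. The other intersections do not separate $U$, and away from them $q|_U$ is a totally geodesic local isometry. A tangent plane of curvature zero in $H\times H$ is tangent to a unique flat. By continuation, $q$ maps $\overline U$ isometrically into a flat $F$, taking boundary lines into graphs. A line $F\cap\gr(a)$ that met $q(U)$ would lie in it entirely, and would give a line of the kind we have removed. Hence $q(U)$ is a panel. It has a continuous lift, so by Corollary \ref{nolift} it is not crossed.

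A line $\{(x,ax)\mid x\in\ell\}$ lies in only one flat, so $F$ is the same for all $U$. Thus $q(P)$ is a connected union of closed panels of $F$ that contains no crossing point. It contains no cell, and so it is a strip of width less than $R$. By \eqref{apart}, a perpendicular cross-section $\sigma$ of this strip meets at most one graph from each $C_i$.

The preimage of $\sigma$ in $Y_i$ is therefore a double cover of its preimage in $Y_{i-1}$, branched over at most one point. Such a cover of a forest is a forest, so the preimage of $\sigma$ in $Y_n$ is a finite forest. But a line in $P$ that is perpendicular to the removed lines and lies over $\sigma$ projects to a locally injective path of infinite length in this forest. This is impossible.
\end{proof}

\begin{theorem}\label{main}
There is a smooth complex projective surface $M$ that has two Kodaira fibrations and whose fundamental group is hyperbolic. It carries a locally CAT(0) metric.
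\end{theorem}

\begin{proof}
Let $X=\pi_n\backslash H$, where $\pi_n$ is the last period in the tower, and let $M$ be the quotient of $Y_n$ by $\pi_n\times\pi_n$. It is a smooth finite cover of $X\times X$, hence projective. Near a ramification point it has coordinates $(x,w)$ in which the covering is $(x,w)\mapsto(x,ax+w^2)$. So both projections $M\to X$ are holomorphic submersions, and their fibers are connected.

By the Flat Plane Theorem \cite[III.H.1.5]{bh}, a proper cocompact CAT(0) space with no isometrically embedded Euclidean plane is hyperbolic. So Proposition \ref{noflat} shows that the fundamental group of $M$ is hyperbolic. If the fibers of either projection were all isomorphic, then its monodromy would be finite and this group would contain $\Z^2$. Hence both projections are Kodaira fibrations.
\end{proof}

Farb and Mosher \cite{fm} proved that the monodromy of a hyperbolic extension of a closed surface group has finite kernel and convex cocompact image, and that the elements of infinite order in such an image are pseudo-Anosov. Since the group of the base is torsion-free, we obtain:

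\begin{corollary}
There is a holomorphic family of smooth curves over a compact Riemann surface of genus at least two whose monodromy is injective, purely pseudo-Anosov and convex cocompact. Its total space is atoroidal.
\end{corollary}

\end{document}
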